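\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,esint,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\El}{\mathcal{E}_\Lambda}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\Ex}{\mathcal{X}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\allowdisplaybreaks

\begin{document}

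\title[Transport noise and singularities of parabolic systems]{On the prevention of singularities\\ in parabolic systems by transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions to uniformly parabolic systems with measurable coefficients can blow up from smooth data. Beck and Flandoli asked whether transport noise prevents this. We show that it does if its intensity exceeds a threshold depending on the coefficients only through their ellipticity: almost surely, weak solutions are then H\"older continuous, and any exponent below one can be reached. We also show that weak noise does not suffice. For quasilinear systems, finitely many random shear flows yield global regularity with high probability. The main tool is a stochastic Meyers estimate whose exponent tends to infinity with the intensity of the noise. It is obtained from a scaling limit that holds in the energy norm and at every scale.
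\end{abstract}

\maketitle

\section{Introduction and statement of the main results}
This paper concerns the regularity of solutions to parabolic \emph{systems} perturbed by transport noise:
\begin{equation}\label{eq:linear}
\partial_t u=\nabla\cdot\big(A(t,x)\nabla u\big)+\sum_{n\geq1}(\sigma_n\cdot\nabla)u\circ\dot W^n_t\qquad\text{on }[0,T]\times D.
\end{equation}
Here $D\subseteq\R^d$ is open, $d\geq2$, the unknown $u$ takes values in $\R^m$, the $W^n$ are independent Brownian motions, and $\circ$ stands for Stratonovich integration. The coefficient $A$ is a deterministic Borel map with values in
\[
\El=\big\{A:\R^{m\times d}\to\R^{m\times d}\text{ linear}\ :\ A\xi:\xi\geq|\xi|^2,\ |A\xi|\leq\Lambda|\xi|\ \text{ for all }\xi\big\},
\]
where $\Lambda\geq1$. We call $\sigma=(\sigma_n)_{n\geq1}$ a \emph{noise of intensity $\mu>0$} if it is a continuous map $\R^d\to\ell^2(\R^d)$, each $\sigma_n$ is divergence-free, and
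\begin{equation}\label{eq:isotropy}
\frac12\sum_{n\geq1}\sigma_n(x)\otimes\sigma_n(x)=\mu\,\Id\qquad\text{for all }x.
\end{equation}
The basic example is the \emph{constant noise} $\sigma_n=\sqrt{2\mu}\,e_n$, $1\leq n\leq d$.

Without noise, the theorem of De Giorgi and Nash gives H\"older continuity if $m=1$. For systems it fails. De Giorgi \cite{DG68} found singular stationary solutions. Singularities forming in finite time from regular data were constructed by Star\'a, John and Mal\'y \cite{SJM86,SJ95} for $d\geq3$, and by Mooney \cite{M17} for $d=2$. Continuity is known under structural conditions, for instance when $A$ is close to a multiple of the identity \cite{K94}. What survives in general is Meyers' estimate \cite{Me63}, namely $\nabla u\in L^p_\loc$ for some $p$ slightly larger than $2$. For its sharpness in the parabolic setting, see \cite{BMV24}.

After the discovery that transport noise restores well-posedness of transport equations \cite{FGP10}, Beck and Flandoli \cite{BF13} asked whether noise can also prevent these singularities. They extended the result of \cite{K94} to the stochastic setting. For linear systems outside that theory, they proved that the \emph{mean} of the solution is regular. Indeed, $\E u$ solves the deterministic system with coefficient $A+\mu\,\Id$, which is close to a multiple of the identity for large $\mu$. They left open the question for the solution itself. The difficulty is that the additional diffusion $\mu\Delta$ is invisible in the energy balance of $u$. For constant noise, each path of $u$ solves, in a moving frame, a system with coefficients in the same class $\El$.

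We answer this question for \eqref{eq:linear}. We also treat the quasilinear problem
\begin{equation}\label{eq:quasilinear}
\left\{
\begin{aligned}
\partial_t u&=\nabla\cdot\big(A(t,x,u)\nabla u\big)+\sum_{n\geq1}(\sigma_n\cdot\nabla)u\circ\dot W^n_t&&\text{on }\T^d,\\
u(0,\cdot)&=u_0&&\text{on }\T^d,
\end{aligned}
\right.
\end{equation}
where $\T^d=(\R/\Z)^d$. Deterministic systems of this type can develop interior discontinuities even if $A=A(u)$ is smooth \cite{M17}.

\subsection{Regularity results}
Weak solutions are defined in Definition \ref{def:sol}.

\begin{theorem}[Strong noise prevents singularities -- Linear systems]\label{t:linear}
For all $\alpha\in(0,1)$ and $p\in[2,\infty)$ there exists $\mu_0=\mu_0(d,m,\Lambda,\alpha,p)$ with the following property. Let $\sigma$ be a noise of intensity $\mu\geq\mu_0$ and let $A:[0,T]\times D\to\El$ be Borel. Then every weak solution $u$ to \eqref{eq:linear} satisfies
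\[
u\in C^{\alpha/2,\alpha}_\loc((0,T]\times D)\quad\text{and}\quad\nabla u\in L^p_\loc((0,T]\times D)\qquad\text{almost surely.}
\]
\end{theorem}

The theorem applies to the constant noise and to the coefficients of all the linear counterexamples mentioned above. Moment bounds are given in Proposition \ref{p:local}. The conclusion is false without noise even for $m=1$, since the De Giorgi--Nash exponent is small when $\Lambda$ is large.

Our second result shows that the assumption on the intensity cannot be dropped.

\begin{theorem}[Weak noise does not prevent singularities]\label{t:weak}
Let $m\geq3$ and let $\sigma$ be the constant noise of intensity $\mu>0$. There is an absolute constant $C$ such that the following holds if $\Lambda\geq C(1+\mu)$. There exist a Borel map $A:[0,1]\times B_1\to\El$ and a weak solution $u$ to \eqref{eq:linear} on $[0,1]\times B_1$, with smooth deterministic initial datum, which is almost surely unbounded in every neighborhood of a fixed interior point.
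\end{theorem}

For \eqref{eq:quasilinear}, constant noise is useless. If $v$ solves the deterministic system with $A=A(u)$, then $v(t,x+\sqrt{2\mu}\,W_t)$ solves the stochastic one, an obstruction already noted in \cite{FGP10}. We use instead the $2d$ shear flows
\begin{equation}\label{eq:shear}
\sqrt{2\mu}\,\cos(2\pi Nx_{i+1})\,e_i,\qquad\sqrt{2\mu}\,\sin(2\pi Nx_{i+1})\,e_i,\qquad1\leq i\leq d,
\end{equation}
where $x_{d+1}=x_1$ and $N\geq1$ is an integer. They form a noise of intensity $\mu$.

\begin{theorem}[Global regularity by transport noise -- Quasilinear systems]\label{t:quasi}
Let $p>2(d+2)$. There exists $\mu_1=\mu_1(d,m,\Lambda,p)$ such that for every $\mu\geq\mu_1$ the following holds with a constant $C=C(d,m,\Lambda,p,\mu)$. Let $A:\R_+\times\T^d\times\R^m\to\El$ be Borel and $K$-Lipschitz in the last variable. Let $u_0$ be deterministic with $\|\nabla u_0\|_{L^\infty}\leq L$, and let $\sigma$ be given by \eqref{eq:shear}. Then for every global weak solution $u$ to \eqref{eq:quasilinear} there is an event $\Omega_0$ with
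\[
\P(\Omega_0)\geq1-C(KL)^pN^{d+2-p/2}
\]
on which $\nabla u\in L^p(\R_+\times\T^d)$ and
\[
u\in C^{\alpha/2,\alpha}([0,T]\times\T^d)\qquad\text{for all }T<\infty\text{ and }\alpha<1-\tfrac{d+2}{p}.
\]
Every other weak solution with the same data and Brownian motions coincides with $u$ almost surely on $\Omega_0$.
\end{theorem}

Thus, given $K$, $L$ and $\varepsilon>0$, one smooth noise gives regularity for all times with probability at least $1-\varepsilon$. Only its frequency $N$, and not its intensity, depends on $(K,L,\varepsilon)$. Global weak solutions to \eqref{eq:quasilinear} exist on a suitable probability space by the usual Galerkin and compactness method, as in \cite{FG95}. The proof does not use how they are constructed.

\begin{remark}[Scope of the results]
\
\begin{itemize}
\item In Theorem \ref{t:linear} one cannot allow arbitrary adapted coefficients, because $A(t,x+\sqrt{2\mu}\,W_t)$ cancels the constant noise. For the same reason, the exceptional null set must depend on $A$.
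\item We do not identify the optimal threshold $\mu_0$. By Theorem \ref{t:weak}, for $m\geq3$ it grows at least linearly in $\Lambda$.
\item We make no claim about fluxes that depend nonlinearly on $\nabla u$.
\end{itemize}
\end{remark}

\subsection{Heuristics for the effect of the noise}\label{ss:heuristics}
Consider the constant noise and put $X=\sqrt{2\mu}\,W$. The function $v(t,x)=u(t,x-X_t)$ solves a parabolic system with coefficient $A(t,x-X_t)$. A Fourier mode of $A$ with frequency $k$ influences $\nabla v$ during a time of order $|k|^{-2}$, while its phase is randomized in a time of order $(\mu|k|^2)^{-1}$. Its net effect is measured by
\[
\E\Big|\int_0^\infty|k|^2e^{-|k|^2s}e^{\mathrm{i}k\cdot X_s}\,\dd s\Big|^2=\frac1{1+\mu}.
\]
This is small for large $\mu$, \emph{uniformly in $k$}. On a typical parabolic cube of any size, $v$ should therefore behave as if $A$ were smooth in space. On a small fraction of the cubes, however, $X$ moves slowly and no averaging takes place. Such cubes occur at all scales, and one has to show that the solution cannot concentrate on them. Theorem \ref{t:weak} shows that the outcome depends on $\mu$.

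\subsection{Strategy, novelty and comparison}

\subsubsection{Strategy}
All positive results rest on the following estimate, see Theorem \ref{t:meyers}.

\smallskip

{\sc Main Step.} For constant noise of intensity $\mu\geq C_*^p$, where $C_*=C_*(d,m,\Lambda)$, the solution to \eqref{eq:linear} on $\R^d$ with zero initial datum and an adapted forcing $\nabla\cdot f$ satisfies
\begin{equation}\label{eq:main_step}
\E\int_0^\infty\!\!\int_{\R^d}|\nabla u|^p\,\dd x\,\dd t\leq C\,\E\int_0^\infty\!\!\int_{\R^d}|f|^p\,\dd x\,\dd t.
\end{equation}

Theorem \ref{t:linear} follows by taking $p>d+2$ and freezing the noise. In Theorem \ref{t:quasi}, a scaling limit controls the scales larger than $1/N$. At the smaller scales the dependence of $A$ on $u$ is a perturbation, and \eqref{eq:main_step} applies.

\subsubsection{Novelty -- Improved Meyers' estimates via scaling limits}
Our starting point is an idea of Agresti \cite{A24}. He proved \eqref{eq:main_step} for $A=\Id$, rough noise and $p$ close to $2$ (see also \cite{BV25}). He then used it to show that the scaling limits of \cite{G20,FL21,FGL21} hold in strong topologies. The point is that Meyers' estimates depend only on boundedness and parabolicity, and hence remain uniform while the noise creates an additional diffusion.

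We use this link between Meyers' estimates and strong scaling limits in both directions. First, we prove a limit theorem as $\mu\to\infty$ which is strong in the energy norm and uniform over all coefficients (Proposition \ref{p:scaling}). Applied at every scale, it raises the Meyers exponent from $2+\varepsilon$ to any prescribed value. Second, the improved estimate upgrades the scaling limit $N\to\infty$ to a control in the supremum norm (Proposition \ref{p:uniform}).

The passage from an approximation result to an $L^p$-bound follows Caffarelli and Peral \cite{CP98}. In their method the approximation holds on \emph{every} cube. Here it holds only in conditional expectation, and the Calder\'on--Zygmund cubes are random. We select them by a maximal function that looks strictly into the past. The motion of $X$ on a selected cube is then independent of the selection.

\subsubsection{Further comparison with the literature}
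For scalar equations with measurable diffusion and transport noise, continuity at each fixed point was proved in \cite{DG17}, and H\"older continuity for smooth noise in \cite{ASV25}. These results, like the pathwise result of \cite{BF13}, show that deterministic regularity \emph{persists} under noise. We are not aware of earlier pathwise results in which noise removes singularities caused by the leading coefficients of a parabolic system. The smoothing obtained by averaging along Brownian paths is classical for ODEs \cite{D07,CG16}, and Lemma \ref{l:averaging} is an estimate of this kind.

Transport noise is known to prevent blow-up with high probability in several semilinear problems \cite{FL21,FGL21}, including reaction--diffusion systems \cite{AKT26} and the 3D Navier--Stokes equations \cite{A26}. There the diffusion has constant coefficients. Subsection \ref{ss:uniform} borrows its architecture from \cite{A26}, which adapts the iteration of Avellaneda and Lin \cite{AL87}: a stochastic Caccioppoli inequality and a local scaling limit at large scales, and local maximal regularity at the scale of the noise. What is new in that part is the treatment of a rough, solution-dependent leading operator.

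\section{Preliminaries}

\subsection{Notation}
We work on a filtered probability space $(\Omega,\mathscr A,(\F_t)_{t\geq0},\P)$ satisfying the usual conditions, and the $W^n$ are $(\F_t)$-Brownian motions. A random field on space-time is \emph{progressive} if it is measurable for the product of the progressive and the spatial Borel $\sigma$-algebras. It is \emph{known at time $s$} if it is measurable for the product of $\F_s$ and the Borel $\sigma$-algebra of space-time. Coefficients are extended by $\Id$ outside their domain.

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2$ in the space variable, $P_t=e^{t\Delta}$, and $B_r=B_r(0)$. Euclidean, operator and $\ell^2$-norms are all denoted by $|\cdot|$. The space $C^{\alpha/2,\alpha}$ consists of the bounded functions that are $\alpha/2$-H\"older in time and $\alpha$-H\"older in space. Constants $C$ may always depend on $(d,m,\Lambda)$. Other dependencies are indicated.

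\subsection{Structure of the noise}
Since $\nabla\cdot\sigma_n=0$, the Stratonovich correction in \eqref{eq:linear} equals $\mu\Delta u$ by \eqref{eq:isotropy}. We always read \eqref{eq:linear} and \eqref{eq:quasilinear} as special cases of the It\^o equation
\begin{equation}\label{eq:ito}
\dd u=\big[\nabla\cdot(a\nabla u+f)+\mu\Delta u\big]\dd t+\sum_{n\geq1}\big[(\sigma_n\cdot\nabla)u+g_n\big]\dd W^n_t,
\end{equation}
where $a,f,g$ are progressive and $a$ takes values in $\El$. We call \eqref{eq:ito} \emph{homogeneous} if $f=g=0$. The change of variables $(t,x)\mapsto(s+r^2t,x_0+rx)$ preserves the form of \eqref{eq:ito} and the values of $\mu$ and $\Lambda$. The new noise is $\sigma(x_0+r\,\cdot)$, the new Brownian motions are $r^{-1}(W^n_{s+r^2t}-W^n_s)$, and the new filtration is $(\F_{s+r^2t})_t$.

If $\sigma$ does not depend on $x$, then $X=\sum_n\sigma_nW^n$ is a Brownian motion in $\R^d$ with generator $\mu\Delta$. In this case, by the It\^o--Wentzell formula \cite[Lemma 4.7]{Kr99}, $u$ solves \eqref{eq:ito} on $\R^d$ with $g=0$ if and only if $v(t,x)=u(t,x-X_t)$ solves, path by path,
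\begin{equation}\label{eq:frame}
\partial_tv=\nabla\cdot\big(a(t,x-X_t)\nabla v+f(t,x-X_t)\big).
\end{equation}

\subsection{Solution concept and known estimates}

\begin{definition}[Weak solutions]\label{def:sol}
Let $D$ be $\T^d$ or an open subset of $\R^d$. A \emph{weak solution} to \eqref{eq:ito} on $[0,T]\times D$ is a progressive field $u$ with paths in $C([0,T];L^2(D))\cap L^2(0,T;H^1(D))$ which satisfies the time-integrated form of \eqref{eq:ito} when tested against $C^\infty_c(D;\R^m)$. It is \emph{global} if this holds for all $T<\infty$.
\end{definition}

We use the following standard facts.
\begin{enumerate}[{\rm(F1)}]
\item Let $D\in\{\R^d,\T^d\}$. For any Borel $\sigma$ satisfying \eqref{eq:isotropy}, equation \eqref{eq:ito} is coercive. For square-integrable data it has a unique weak solution, whose energy norm is square-integrable. Uniqueness also holds up to stopping times, and It\^o's formula applies to quadratic functionals of the solution. See \cite[Chapter 4]{LR15}.
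\item Let $D=\R^d$, $a=\Id$, $f=0$, $u(0)=0$, and let $\sigma$ be independent of $x$. For $q\in[2,\infty)$ one has $\|\nabla u\|_{L^q}\leq C(q,\mu)\|g\|_{L^q}$, with norms taken on $\Omega\times(0,1)\times\R^d$. See \cite[Theorem 5.1]{Kr99}.
\item Let $\tau\leq T$ be a stopping time, $p>d+2$ and $0<\alpha<1-(d+2)/p$. If $z(0)=0$ and $\dd z=(\nabla\cdot F+F_0)\,\dd t+\sum_nG_n\,\dd W^n$ on $[0,\tau]\times\R^d$, then
\[
\E\|z\|^p_{C^{\alpha/2,\alpha}([0,\tau]\times\R^d)}\leq C(p,\alpha,T)\,\E\int_0^\tau\!\!\int_{\R^d}\big(|z|+|\nabla z|+|F|+|F_0|+|G|\big)^p.
\]
This is \cite[Theorem 7.2]{Kr99} combined with the Sobolev embedding.
\end{enumerate}
Finally, let $\sigma$ be given by \eqref{eq:shear} and let $e$ be a weak solution to $\dd e=[\nabla\cdot F+\mu\Delta e]\,\dd t+\sum_n(\sigma_n\cdot\nabla)e\,\dd W^n$ on $\T^d$, with $F$ almost surely square-integrable. Then the mean of $e$ is conserved, and It\^o's formula gives the pathwise identity
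\begin{equation}\label{eq:energy_torus}
\frac12\frac{\dd}{\dd t}\|e\|^2=-(F,\nabla e).
\end{equation}

\section{Stochastic Meyers' estimates with arbitrary exponent}\label{s:meyers}
In this section $\sigma$ does not depend on $x$, and \emph{no constant depends on $\mu$}.

\begin{theorem}[Meyers' estimates -- Large exponents]\label{t:meyers}
There exists $C_*=C_*(d,m,\Lambda)\geq1$ such that the following holds for all $p\in[2,\infty)$ and $\mu\geq C_*^p$. Let $A$ be an $\El$-valued field known at time $0$, and let $f\in(L^2\cap L^p)(\Omega\times\R_+\times\R^d)$ be progressive. Then the solution to \eqref{eq:ito} on $\R^d$ with $a=A$, $g=0$ and $u(0)=0$ satisfies \eqref{eq:main_step} with $C=C(d,m,\Lambda,p)$.
\end{theorem}

By \eqref{eq:frame} we may work in the moving frame. For the rest of this section we set
\[
a(t,x)=A(t,x-X_t).
\]

\subsection{Scaling limit at unit scale}
Let $\rho(x)=\exp(-\sqrt{1+|x|^2})$, so that $|\nabla^k\rho^{\pm1}|\leq C_k\rho^{\pm1}$, and put
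\[
|v|_\rho=\min_{c\in\R^m}\|\rho(v-c)\|.
\]

\begin{proposition}[Scaling limit -- Large intensity]\label{p:scaling}
Let $\mu\geq1$ and let $A$ be an $\El$-valued field known at time $0$. Let $v_0:\Omega\to L^2(\R^d)$ be $\F_0$-measurable with $\E|v_0|_\rho^2<\infty$, and let $v$ solve $\partial_tv=\nabla\cdot(a\nabla v)$ with $v(0)=v_0$. Then there is a random field $\bar v$ such that
\begin{align}
\rho\,|\nabla\bar v|&\leq C|v_0|_\rho\qquad\text{on }(\tfrac12,2)\times\R^d,\text{ almost surely},\label{eq:vbar_bound}\\
\E\int_{1/2}^2\|\rho\nabla(v-\bar v)\|^2\,\dd t&\leq C\mu^{-1/5}\,\E|v_0|^2_\rho.\label{eq:vbar_close}
\end{align}
\end{proposition}

The proof needs two lemmas. The first is deterministic.

\begin{lemma}[Weighted energy estimate]\label{l:weighted}
One has $|v|_\rho\leq C\|\rho\nabla v\|$. Moreover, let $\tilde a$ be measurable with values in $\El$ and let $0<t-s\leq6$. Suppose that $\partial_tv=\nabla\cdot(\tilde a\nabla v+f)$, with $\rho v\in L^2(s,t;H^1)$ and $\rho f\in L^2(s,t;L^2)$. Then
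\begin{equation}\label{eq:weighted}
\|\rho v(t)\|^2+\int_s^t\|\rho\nabla v\|^2\leq C\|\rho v(s)\|^2+C\int_s^t\|\rho f\|^2.
\end{equation}
The same holds with $|v(t)|_\rho$ and $|v(s)|_\rho$ in place of $\|\rho v(t)\|$ and $\|\rho v(s)\|$.
\end{lemma}

\begin{proof}
The first claim is the Poincar\'e inequality for the finite log-concave measure $\rho^2\dd x$, see \cite{B99}. For \eqref{eq:weighted}, test the equation with $\rho^2v$, and use $|\nabla\rho|\leq\rho$ and the inequalities of Young and Gronwall. The last claim follows by applying \eqref{eq:weighted} to $v-c$.
\end{proof}

The second lemma is the only place in this section where the size of $\mu$ produces a gain. Put $b=a-P_1a$, $\Lo=1-\Delta$ and $h=\mu^{-2/5}$.

\begin{lemma}[Averaging of the rough part of the coefficient]\label{l:averaging}
Let $\psi\in L^2(\Omega\times(0,2);H^1(\R^d;\R^{m\times d}))$. Assume that $\psi(t)=0$ for $t<h$ and that $\psi(t)$ is $\F_{t-h}$-measurable for $t\geq h$. Then the solution to $\partial_tY+\Lo Y=b\psi$, $Y(0)=0$, satisfies
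\[
\E\int_0^2\|Y\|_{H^2}^2\,\dd t\leq C\mu^{-1/5}\,\E\int_0^2\|\psi\|_{H^1}^2\,\dd t.
\]
\end{lemma}

\begin{proof}
Let $F=b\psi$, extended by zero for $t>2$, and let $I=\E\int_0^2\|\psi\|_{H^1}^2\,\dd t$. Duhamel's formula and Plancherel's theorem give
\begin{equation}\label{eq:double}
\E\int_0^\infty\|\Lo Y\|^2\,\dd t=\iint_{0<s<t<2}\E\big(F(t),\Lo e^{-(t-s)\Lo}F(s)\big)\,\dd s\,\dd t.
\end{equation}
Only $t\geq h$ contributes. Since $A$ is known at time $0$, for $s<t$ we have
\[
\beta(s,t,x):=\E[b(t,x)\,|\,\F_s]=\big[P_{\mu(t-s)}(\Id-P_1)A(t)\big](x-X_s).
\]
For fixed $(t,x)$ this is a martingale in $s$, bounded by $C$, with $\dd\beta=-\nabla\beta\cdot\dd X_s$. The It\^o isometry and the bound $\|\partial_rP_r\|_{L^\infty\to L^\infty}\leq C/r$ yield, respectively,
\begin{equation}\label{eq:beta}
\E\Big[\int_{t-h}^t|\nabla\beta(s,t,x)|^2\,\dd s\,\Big|\,\F_{t-h}\Big]\leq\frac C\mu,\qquad|\beta(t-h,t,x)|\leq\frac{C}{\mu h}.
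\end{equation}

Suppose first that $t-s\geq h$. Then $F(s)$ and $\psi(t)$ are $\F_{t-h}$-measurable, so $F(t)$ may be replaced in \eqref{eq:double} by $\beta(t-h,t)\psi(t)$. The operator $\Lo e^{-(t-s)\Lo}$ has norm at most $1/h$ on $L^2$. Hence this region contributes at most $C\mu^{-1}h^{-2}I$.

Suppose next that $t-s<h$. Then $F(s)$ and $\psi(t)$ are $\F_s$-measurable, so $F(t)$ may be replaced by $\beta(s,t)\psi(t)$. By the Cauchy--Schwarz inequality, this region contributes at most
\[
\Big(\E\int_h^2\!\!\int_{t-h}^t\|\beta(s,t)\psi(t)\|_{H^1}^2\,\dd s\,\dd t\Big)^{1/2}\Big(\E\int_0^2\!\!\int_s^\infty\|\Lo^{1/2}e^{-(t-s)\Lo}F(s)\|^2\,\dd t\,\dd s\Big)^{1/2}.
\]
The second expectation equals $\frac12\E\int_0^2\|F\|^2\leq CI$. In the first one we use the product rule, $|\beta|\leq C$ and \eqref{eq:beta}, recalling that $\psi(t)$ is $\F_{t-h}$-measurable. This bounds it by $C(h+\mu^{-1})I$. The lemma follows since $(h+\mu^{-1})^{1/2}+\mu^{-1}h^{-2}\leq3\mu^{-1/5}$.
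\end{proof}

\begin{proof}[Proof of Proposition \ref{p:scaling}]
\emph{Step 1: Construction of $\bar v$.} By Lemma \ref{l:weighted} and Fubini's theorem, there is a deterministic $s\in(0,\frac14)$ such that $v(s)\in H^1$ almost surely and
\[
\Theta:=\|\rho\nabla v(s)\|\quad\text{satisfies}\quad\E\,\Theta^2\leq C\,\E|v_0|_\rho^2.
\]
The field $\bar a=P_1a$ takes values in the convex set $\El$, and $|\nabla^k\bar a|\leq C_k$ for all $k$. Let $\bar v$ be the adapted solution to
\[
\partial_t\bar v=\nabla\cdot(\bar a\nabla\bar v)\quad\text{on }(s,2)\times\R^d,\qquad\bar v(s)=v(s).
\]
Lemma \ref{l:weighted} gives $\int_s^2\|\rho\nabla\bar v\|^2\leq C|v(s)|_\rho^2\leq C\min\{\Theta^2,|v_0|_\rho^2\}$. Each $\partial_i\bar v$ solves the same system with $f=(\partial_i\bar a)\nabla\bar v$. Therefore
\begin{equation}\label{eq:H2}
\sup_{s<t<2}\|\rho\nabla\bar v(t)\|^2+\int_s^2\|\rho\nabla^2\bar v\|^2\leq C\Theta^2.
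\end{equation}

Now differentiate $k$ times, for $k=1,2,\dots$, and apply \eqref{eq:weighted} from a time in $(\frac12-2^{-k-1},\frac12-2^{-k-2})$ at which $\|\rho\nabla^k\bar v\|^2$ does not exceed its mean over that interval. By induction, $\|\rho\nabla^k\bar v(t)\|\leq C_k|v_0|_\rho$ for $t\in(\frac12,2)$. The Sobolev embedding gives \eqref{eq:vbar_bound}.

\smallskip

\emph{Step 2: Delay in time.} Put $\phi=\one_{(s,2)}\,\rho\nabla\bar v$ and $\psi(t)=\phi(t-h)$. By \eqref{eq:H2} and the equation for $\bar v$,
\[
\|\phi\|_{L^\infty(s,2;L^2)}+\|\phi\|_{L^2(s,2;H^1)}+\|\partial_t\phi\|_{L^2(s,2;H^{-1})}\leq C\Theta.
\]
On $(s,s+h)$ we use the first of these bounds. On $(s+h,2)$ we use the other two and $\|\cdot\|^2\leq\|\cdot\|_{H^{-1}}\|\cdot\|_{H^1}$. We obtain
\begin{equation}\label{eq:delay}
\int_s^2\|\phi-\psi\|^2\,\dd t\leq Ch\,\Theta^2.
\end{equation}

\smallskip

\emph{Step 3: Conclusion.} Let $Y$ be associated with $\psi$ as in Lemma \ref{l:averaging}. It vanishes for $t\leq s$. The difference $z=v-\bar v$ satisfies $z(s)=0$ and $\partial_tz=\nabla\cdot(a\nabla z+\rho^{-1}b\phi)$. Let $y=\nabla\cdot(\rho^{-1}Y)$, so that $\|\rho y\|+\|\rho\nabla y\|\leq C\|Y\|_{H^2}$. Since $b\psi=\partial_tY+\Lo Y$,
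\[
\partial_t(z-y)=\nabla\cdot\Big(a\nabla(z-y)+a\nabla y+\rho^{-1}\big[\Lo Y+b(\phi-\psi)\big]\Big).
\]
By \eqref{eq:weighted},
\[
\int_s^2\|\rho\nabla z\|^2\leq C\int_s^2\big(\|Y\|_{H^2}^2+\|\phi-\psi\|^2\big).
\]
By Lemma \ref{l:averaging} and \eqref{eq:delay}, the expectation of the right-hand side is at most $C(\mu^{-1/5}+h)\,\E\,\Theta^2$. This proves \eqref{eq:vbar_close}.
\end{proof}

\subsection{Proof of Theorem \ref{t:meyers}}
We again write $f$ for the progressive field $f(t,x-X_t)$. Thus $\partial_tv=\nabla\cdot(a\nabla v+f)$, and we set $v=0$ and $f=0$ for $t\leq0$. The energy inequality
\begin{equation}\label{eq:global_energy}
\|v(t)\|^2+\int_0^t\|\nabla v\|^2\leq\int_0^t\|f\|^2
\end{equation}
settles the case $p=2$. Let $p>2$ and $\mu\geq1$.

\smallskip

\emph{Step 1: A maximal function that looks into the past.} A dyadic cube of side $r\in2^\Z$ is a set $Q=(t_Q,t_Q+r^2]\times(x_Q+[0,r)^d)$ with $t_Q\in r^2\Z$ and $x_Q\in r\Z^d$. We denote its parent by $\widehat Q$. Put
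\[
s_Q=t_Q-r^2,\qquad\rho_Q(x)=\rho\Big(\frac{x-x_Q}r\Big),\qquad\Phi(Q)=\frac1{|Q|}\min_{c\in\R^m}\|\rho_Q(v(s_Q)-c)\|^2.
\]
The variable $\Phi(Q)$ is $\F_{s_Q}$-measurable if $s_Q>0$, and vanishes otherwise. The rescaling
\begin{equation}\label{eq:rescale}
v^Q(t,x)=r^{-1}v(s_Q+r^2t,x_Q+rx)
\end{equation}
preserves gradients, sends $Q$ to $(1,2]\times[0,1)^d$, and gives $\Phi(Q)=|v^Q(0)|_\rho^2$.

Let $M$ be the parabolic Hardy--Littlewood maximal operator on $\R^{1+d}$, and let $f^*=M(|f|^2)$. By the exponential decay of $\rho$,
\begin{equation}\label{eq:maximal}
\frac1{|Q|}\int_{t_Q-7r^2}^{t_Q+r^2}\int_{\R^d}\rho_Q|G|\leq C\,MG(\zeta)\qquad\text{for all }\zeta\in Q.
\end{equation}
We claim that, for all $\zeta\in Q$ and some $C_0\geq1$,
\begin{align}
\fint_Q|\nabla v|^2&\leq C\big(\Phi(Q)+f^*(\zeta)\big),\label{eq:a}\\
\Phi(Q)&\leq\frac C{|Q|}\int_{s_Q-r^2}^{s_Q}\int_{\R^d}\rho_Q^2\big(|\nabla v|^2+|f|^2\big),\label{eq:b}\\
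\Phi(Q)&\leq C_0\big(\Phi(\widehat Q)+f^*(\zeta)\big).\label{eq:c}
\end{align}
All three follow from \eqref{eq:maximal} and Lemma \ref{l:weighted} applied to $v^Q$. For \eqref{eq:a}, use the interval $(0,2)$. For \eqref{eq:b}, use $(s,0)$ and the Poincar\'e inequality at time $s$, and average over $s\in(-1,0)$. For \eqref{eq:c}, start from the time corresponding to $s_{\widehat Q}\in[s_Q-6r^2,s_Q-3r^2]$ and use $\rho_Q\leq C\rho_{\widehat Q}$.

Let $\Phi^*(\zeta)=\sup_{Q\ni\zeta}\Phi(Q)$, and let $\mathfrak m$ be the product of $\P$ and the Lebesgue measure on $\R^{1+d}$. By \eqref{eq:a} and Lebesgue's differentiation theorem,
\begin{equation}\label{eq:domination}
|\nabla v|^2\leq C(\Phi^*+f^*)\qquad\mathfrak m\text{-a.e.}
\end{equation}
By \eqref{eq:b}, $\Phi^*\leq CM(|\nabla v|^2+|f|^2)$. The weak $(1,1)$ inequality and \eqref{eq:global_energy} give
\begin{equation}\label{eq:apriori}
\sup_{\lambda>0}\lambda\,\mathfrak m(\Phi^*>\lambda)<\infty.
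\end{equation}

\smallskip

\emph{Step 2: There are $\Gamma,C_2\geq1$, depending only on $(d,m,\Lambda)$, such that for all $\lambda>0$ and $\varepsilon\in(0,1]$,}
\begin{equation}\label{eq:good_lambda}
\mathfrak m\big(\Phi^*>\Gamma\lambda,\ f^*\leq\varepsilon\lambda\big)\leq C_2\big(\varepsilon+\mu^{-1/5}\big)\,\mathfrak m(\Phi^*>\lambda).
\end{equation}
For each dyadic cube $Q$ consider the event
\[
\Omega_Q=\big\{\lambda<\Phi(Q)\leq2C_0\lambda,\ \ \Phi(\widetilde Q)\leq\lambda\text{ for all dyadic }\widetilde Q\supsetneq Q\big\}.
\]
It is empty if $s_Q\leq0$. Otherwise $\Omega_Q\in\F_{s_Q}$, because $s_{\widetilde Q}<s_Q$ for every ancestor $\widetilde Q$. For fixed $\omega$, the cubes with $\omega\in\Omega_Q$ are disjoint and contained in $\{\Phi^*>\lambda\}$. Hence
\begin{equation}\label{eq:packing}
\sum_Q|Q|\,\P(\Omega_Q)\leq\mathfrak m(\Phi^*>\lambda).
\end{equation}

Let $\Gamma\geq2C_0$, and let $S=\{\Phi^*>\Gamma\lambda,\ f^*\leq\varepsilon\lambda\}$, viewed as a random subset of $\R^{1+d}$. By \eqref{eq:global_energy}, almost surely $\Phi(Q)\to0$ as $|Q|\to\infty$. So each $\zeta\in S$ lies in a maximal cube $Q$ with $\Phi(Q)>\lambda$, and \eqref{eq:c} shows that $\Omega_Q$ occurs. In view of \eqref{eq:packing}, it suffices to prove, for each fixed $Q$ with $s_Q>0$, that
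\begin{equation}\label{eq:one_cube}
\E\big[\one_{\Omega_Q}|S\cap Q|\big]\leq C_2\big(\varepsilon+\mu^{-1/5}\big)|Q|\,\P(\Omega_Q).
\end{equation}

Apply the rescaling \eqref{eq:rescale}. The new coefficient is $A^Q(t,x-X^Q_t)$, where
\[
A^Q(t,x)=A(s_Q+r^2t,\,x_Q+rx-X_{s_Q}),\qquad X^Q_t=r^{-1}(X_{s_Q+r^2t}-X_{s_Q}).
\]
For the filtration $(\F_{s_Q+r^2t})_t$, the field $A^Q$ is known at time $0$ and $X^Q$ is a Brownian motion with generator $\mu\Delta$. We may therefore assume that $Q=(1,2]\times[0,1)^d$ and $\Omega_Q\in\F_0$, with $v(0)$ now a nonzero $\F_0$-measurable datum.

Let $v'$ solve $\partial_tv'=\nabla\cdot(a\nabla v')$ with $v'(0)=\one_{\Omega_Q}v(0)$. Then $|v'(0)|_\rho^2\leq2C_0\lambda\one_{\Omega_Q}$. Proposition \ref{p:scaling} provides $\bar v$ with
\begin{equation}\label{eq:apply_scaling}
\rho^2|\nabla\bar v|^2\leq C\lambda\ \text{ on }(\tfrac12,2)\times\R^d,\qquad\E\int_{1/2}^2\|\rho\nabla(v'-\bar v)\|^2\leq C\mu^{-1/5}\lambda\,\P(\Omega_Q).
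\end{equation}
Put $J=\one_{(1/2,2)}\,\rho^2|\nabla(v-\bar v)|^2$.

Suppose that $\Omega_Q$ occurs and that $\zeta\in S\cap Q$. Since $\Phi\leq\Gamma\lambda$ on $Q$ and its ancestors, there is a cube $Q'\subsetneq Q$ containing $\zeta$ with $\Phi(Q')>\Gamma\lambda$. Its side $r'$ is at most $\frac12$. Consequently $(s_{Q'}-r'^2,s_{Q'})\subseteq(\frac12,2)$ and $\rho_{Q'}\leq C\rho^2$. On that time interval,
\[
\rho_{Q'}^2|\nabla v|^2\leq C\rho_{Q'}\,(\lambda+J).
\]
By \eqref{eq:b}, \eqref{eq:maximal} and $f^*(\zeta)\leq\lambda$, we get $\Gamma\lambda<C_1(\lambda+MJ(\zeta))$, where $C_1$ does not depend on $\Gamma$. Fix $\Gamma=2\max\{C_0,C_1\}$. Then $MJ(\zeta)>\lambda$.

Moreover, if $\Omega_Q$ occurs and $S\cap Q$ is nonempty, then \eqref{eq:weighted} and \eqref{eq:maximal} give
\[
\int_0^2\|\rho\nabla(v-v')\|^2\leq C\int_0^2\|\rho f\|^2\leq C\varepsilon\lambda.
\]
The weak $(1,1)$ inequality now shows that, on $\Omega_Q$,
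\[
|S\cap Q|\leq C\varepsilon+\frac C\lambda\int_{1/2}^2\|\rho\nabla(v'-\bar v)\|^2.
\]
Taking expectations and using \eqref{eq:apply_scaling}, we obtain \eqref{eq:one_cube}.

\smallskip

\emph{Step 3: Conclusion.} Let $\varepsilon=(4C_2\Gamma^{p/2})^{-1}$ and $C_*=(4C_2\Gamma)^{5/2}$. Then $\mu\geq C_*^p$ implies $\mu^{-1/5}\leq\varepsilon$. By \eqref{eq:apriori} and $p>2$, the integral $I_k=\int_0^k\lambda^{p/2-1}\mathfrak m(\Phi^*>\lambda)\,\dd\lambda$ is finite for each $k$. By \eqref{eq:good_lambda},
\[
I_k=\Gamma^{p/2}\int_0^{k/\Gamma}\lambda^{p/2-1}\mathfrak m(\Phi^*>\Gamma\lambda)\,\dd\lambda\leq\frac12I_k+C(p)\int(f^*)^{p/2}\,\dd\mathfrak m.
\]
We absorb the first term and let $k\to\infty$. The theorem follows from \eqref{eq:domination} and the boundedness of $M$ on $L^{p/2}$.\qed

\section{Regularity and singularities -- Linear systems}

\subsection{Local estimates}
We now localize Theorem \ref{t:meyers}. In view of Section \ref{s:quasi}, we allow small adapted perturbations of the coefficient.

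\begin{proposition}[Local Meyers' and H\"older estimates]\label{p:local}
Let $p>d+2$, $0<\alpha<1-(d+2)/p$ and $\mu\geq C_*^p$. There exist $\delta\in(0,1)$ and $C$, depending only on $(d,m,\Lambda,p,\alpha,\mu)$, with the following property. Let $\sigma$ be a noise of intensity $\mu$. Let $a$ and $A$ be $\El$-valued, with $a$ progressive and $A$ known at time $0$, and assume that
\[
|a-A|+|\sigma-\sigma(0)|\leq\delta\qquad\text{on }(0,1)\times B_1.
\]
Then every weak solution $u$ to the homogeneous equation \eqref{eq:ito} on $[0,1]\times B_1$ and every stopping time $\tau\leq1$ satisfy
\[
\E\|u\|^p_{C^{\alpha/2,\alpha}((1/2,\tau)\times B_{1/2})}+\E\|\nabla u\|_{L^p((1/2,\tau)\times B_{1/2})}^p\leq C\No^p,
\]
where norms over the empty set are zero and
\[
\No=\Big\|\,\|u\|_{L^\infty(0,\tau;L^2(B_1))}+\|\nabla u\|_{L^2((0,\tau)\times B_1)}\Big\|_{L^{2p}(\Omega)}.
\]
\end{proposition}

\begin{proof}
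Constants may depend on $(p,\alpha,\mu)$. Outside $B_1$ we redefine $a=A$ and $\sigma=\sigma(0)$, which preserves \eqref{eq:isotropy}.

\smallskip

\emph{Step 1: Perturbation.} Fix $q\in[2,p]$. We claim that, if $\delta$ is small, the solution $z$ to \eqref{eq:ito} on $[0,1]\times\R^d$ with $z(0)=0$ and progressive $f,g\in L^2\cap L^q$ satisfies
\begin{equation}\label{eq:perturbed}
\|\nabla z\|_{L^q}\leq C\big(\|f\|_{L^q}+\|g\|_{L^q}\big),
\end{equation}
with norms on $\Omega\times(0,1)\times\R^d$.

Denote by $\mathcal S(f,g)$ the gradient of the solution when $(a,\sigma)$ is replaced by $(A,\sigma(0))$. Let $z_g$ be the solution in (F2) with noise $\sigma(0)$. Then $\mathcal S(f,g)=\nabla z_g+\mathcal S(f+(A-\Id)\nabla z_g,0)$. By (F2) and Theorem \ref{t:meyers}, $\mathcal S$ is bounded in $L^2$ and in $L^q$. In the general case,
\[
\nabla z=\mathcal S\big(f+(a-A)\nabla z,\ g+((\sigma-\sigma(0))\cdot\nabla)z\big).
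\]
For small $\delta$ the associated Neumann series converges in both spaces, which proves \eqref{eq:perturbed}. We shall use only finitely many values of $q$, determined by $d$ and $p$, and we choose $\delta$ accordingly.

\smallskip

\emph{Step 2: Bootstrap.} For $j\geq0$ let $\mathcal Q_j=(\frac12-2^{-j-1},\tau)\times B_{1/2+2^{-j-1}}$. Suppose that
\begin{equation}\label{eq:induction}
\big\|\one_{\mathcal Q_j}(|u|+|\nabla u|)\big\|_{L^q}\leq C\No
\end{equation}
for some $q\in[2,p)$. This holds for $j=0$ and $q=2$.

Let $\eta$ be a smooth deterministic cutoff which equals $1$ on $\mathcal Q_{j+1}$ and whose support is contained in $(\frac12-2^{-j-1},\infty)\times B_{1/2+2^{-j-1}}$. On $[0,\tau]$, the process $z=\eta u$ solves \eqref{eq:ito} on $\R^d$ with an additional drift $f_0$, where
\begin{gather*}
f=-(a+\mu)(u\otimes\nabla\eta),\qquad g_n=-(\sigma_n\cdot\nabla\eta)u,\\
f_0=u\,\partial_t\eta-\big((a+\mu)\nabla u\big)\nabla\eta.
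\end{gather*}
We set these three terms to zero after time $\tau$. With $X=\sum_n\sigma_n(0)W^n$, put
\[
w(t,x)=\int_0^t\big(P_{t-s}f_0(s)\big)(x+X_t-X_s)\,\dd s.
\]
As in \eqref{eq:frame}, $\dd w=[(1+\mu)\Delta w+f_0]\,\dd t+\sum_n(\sigma_n(0)\cdot\nabla)w\,\dd W^n$. Hence, on $[0,\tau]$, the difference $z-w$ is the solution to \eqref{eq:ito} with zero initial datum and forcing terms
\[
f+(a-\Id)\nabla w\qquad\text{and}\qquad g+((\sigma-\sigma(0))\cdot\nabla)w.
\]
Both are bounded pointwise by $CZ$, where $Z=\one_{\mathcal Q_j}|u|+|\nabla w|$.

Let $q^*=q(d+3)/(d+2)$. The gradient of the heat kernel belongs to $L^r((0,1)\times\R^d)$ for $1\leq r<(d+2)/(d+1)$. By Young's inequality we have, path by path,
\[
\|\nabla w\|_{L^{q^*}_{t,x}}\leq C\|f_0\|_{L^q_{t,x}},\qquad\|\nabla w\|_{L^2_{t,x}}\leq C\|f_0\|_{L^2_{t,x}}.
\]
Since $q^*\leq q(d+2)/d$, the Gagliardo--Nirenberg inequality gives
\[
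\|u\|_{L^{q^*}(\mathcal Q_j)}\leq C\|u\|_{L^\infty(0,\tau;L^2(B_1))}+C\|\nabla u\|_{L^q(\mathcal Q_j)}.
\]
Thus $Z$ has norm at most $C\No$ both in $L^q(\Omega;L^{q^*}_{t,x})$ and in $L^{2p}(\Omega;L^2_{t,x})$. Define $\vartheta\in(0,1)$ and $\tilde q$ by
\[
\frac1{\tilde q}=\frac{1-\vartheta}q+\frac\vartheta{2p}=\frac{1-\vartheta}{q^*}+\frac\vartheta2.
\]
By H\"older's inequality, $\|Z\|_{L^{q'}}\leq C\No$ for every $q'\in[2,\tilde q]$. Applying \eqref{eq:perturbed}, we obtain \eqref{eq:induction} with $(j,q)$ replaced by $(j+1,\min\{\tilde q,p\})$.

\smallskip

\emph{Step 3: Conclusion.} Since $1/q-1/q^*\geq1/(p(d+3))$, the number $\vartheta$ is bounded below in terms of $d$ and $p$. So is $1/q-1/\tilde q\geq\vartheta/(2p)$. After finitely many iterations, \eqref{eq:induction} therefore holds with $q=p$. Applying (F3) to $\eta u$, with the next cutoff $\eta$, gives the H\"older bound.
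\end{proof}

\subsection{Proof of Theorem \ref{t:linear}}
Increase $p$ so that $\alpha<1-(d+2)/p$, and let $\mu_0=C_*^p$. Fix a compact subset of $(0,T]\times D$. For small $r$, it is covered by the relative interiors of finitely many sets $(t_0-r^2/2,t_0]\times B_{r/2}(x_0)$, chosen so that $[t_0-r^2,t_0]\times B_r(x_0)\subseteq[0,T]\times D$ and $|\sigma-\sigma(x_0)|\leq\delta$ on $B_r(x_0)$.

Rescale one of the larger cylinders to $[0,1]\times B_1$. Let $\tau_k$ be the first time $t$ at which $\|u(t)\|_{L^2(B_1)}+\|\nabla u\|_{L^2((0,t)\times B_1)}\geq k$, with $\tau_k=1$ if there is none. Proposition \ref{p:local} applies with $a=A$, $\tau=\tau_k$ and $\No\leq2k$. Almost surely $\tau_k=1$ for all large $k$, and the theorem follows.\qed

\subsection{Proof of Theorem \ref{t:weak}}
It suffices to treat $d=2$ and $m=3$, since we may add dummy variables and components. We first construct a solution whose mean is unbounded, and then run infinitely many independent copies of it.

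\smallskip

\emph{Step 1: A building block.} Mooney \cite[Theorem 1.1, Remark 1.2 and Section 5]{M17} constructed a solution $\R^2\times(-\infty,0)\to\R^2$ to a linear uniformly parabolic system with bounded coefficients, with the following properties. It is smooth for negative times, it is locally Lipschitz up to time $0$ away from the origin, and it is unbounded near the origin as time tends to $0$. After an affine change of time we obtain a solution $U$ to $\partial_tU=\nabla\cdot(A_0\nabla U)$ which blows up at $(1,0)$, where
\[
A_0\xi:\xi\geq(2+\mu)|\xi|^2,\qquad|A_0|\leq C(1+\mu).
\]

Let $\eta$ be smooth and compactly supported in space, with $\eta=0$ near $t=0$ and $\eta=1$ near $(1,0)$. Then $\partial_t(\eta U)=\nabla\cdot(A_0\nabla(\eta U)+F_1)+F_0$, where $F_0$ and $F_1$ are bounded and compactly supported. Fix $\chi\in C_c^\infty(\R^2)$ with integral $1$, and put
\[
V(t)=\eta(t)U(t)-\chi\int_0^t\!\!\int_{\R^2}F_0.
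\]
A bounded, compactly supported function with mean zero is the divergence of a bounded, compactly supported field. Applying this to $F_0-\chi\int F_0$, we find that
\[
\partial_tV=\nabla\cdot(A_0\nabla V+F)\quad\text{on }(0,1)\times\R^2,\qquad V(0)=0,
\]
with $F$ bounded and compactly supported. Multiplying $V$ by a constant, we may assume that $|F|\leq1$.

Let $A_1=A_0-\mu\,\Id$, and let $Z$ solve \eqref{eq:ito} on $[0,1]\times\R^2$ with $a=A_1$, $f=F$, $g=0$ and $Z(0)=0$. Taking expectations in the equation and using uniqueness gives $\E Z=V$ on $[0,1)$. Since $V$ is unbounded near $(1,0)$,
\begin{equation}\label{eq:infinite_mean}
\E\|Z\|_{L^\infty((0,1)\times B_1)}=\infty.
\end{equation}

\smallskip

\emph{Step 2: Independent copies.} Let $r_j=1/(2j)$, $t_1=0$ and $t_{j+1}=t_j+r_j^2$. Then $t_j\uparrow t_*<1$. For $t\in(t_j,t_{j+1}]$ put $\kappa_j(t,x)=((t-t_j)/r_j^2,x/r_j)$. Given signs $\epsilon_j\in\{\pm1\}$, define
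\[
a=A_1\circ\kappa_j,\qquad f=\epsilon_j\,F\circ\kappa_j\qquad\text{on }(t_j,t_{j+1}]\times\R^2.
\]
For $t\geq t_*$ let $a=2\,\Id$ and $f=0$. Let $w$ be the solution to \eqref{eq:ito} with these data, $g=0$ and $w(0)=0$. By linearity and scaling,
\[
w=w_j+\epsilon_jr_j\,Z_j\circ\kappa_j\qquad\text{on }(t_j,t_{j+1}]\times\R^2.
\]
Here $w_j$ depends only on the Brownian motions and on $\epsilon_1,\dots,\epsilon_{j-1}$, and the $Z_j$ are independent copies of $Z$. Let $S_j=\|Z_j\|_{L^\infty((0,1)\times B_1)}$ and fix an integer $k\geq1$. By \eqref{eq:infinite_mean}, $\sum_j\P(r_jS_j\geq k)=\infty$. By the Borel--Cantelli lemma, almost surely $r_jS_j\geq k$ for infinitely many $j$.

Now take the signs to be independent, symmetric and independent of the Brownian motions. If $r_jS_j\geq k$, then by the triangle inequality at least one value of $\epsilon_j$ gives
\begin{equation}\label{eq:large}
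\|w\|_{L^\infty((t_j,t_{j+1})\times B_{r_j})}\geq k.
\end{equation}
Given the Brownian motions and the previous signs, \eqref{eq:large} thus has conditional probability at least $\frac12\one_{\{r_jS_j\geq k\}}$. By L\'evy's extension of the Borel--Cantelli lemma, almost surely \eqref{eq:large} holds infinitely often, for every $k$. By Fubini's theorem we can fix deterministic signs for which $w$ is almost surely unbounded in every neighborhood of $(t_*,0)$.

\smallskip

\emph{Step 3: Removal of the forcing.} Let $u=(w,\,x_1+\sqrt{2\mu}\,W^1_t)$. The gradient of the last component is $e_1$. For $\xi=(\xi',\xi'')\in\R^{2\times2}\times\R^2$ define $A\xi=(a\xi'+\xi''_1f,\ 2\xi'')$. Since $a\xi':\xi'\geq2|\xi'|^2$ and $|f|\leq1$, the deterministic field $A$ takes values in $\El$ whenever $\Lambda\geq C(1+\mu)$. Finally, $u$ solves \eqref{eq:linear} with $u(0,x)=(0,0,x_1)$.\qed

\section{Global regularity -- Quasilinear systems}\label{s:quasi}
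In this section $\sigma$ is given by \eqref{eq:shear} and $p>2(d+2)$ is fixed. Functions on $\T^d$ are regarded as periodic functions on $\R^d$. Note that $|\sigma(x)-\sigma(y)|\leq2\pi N\sqrt{2\mu}\,|x-y|$. For $i\neq j$ and $\varphi=\varphi(x_j)$ one has $\varphi'\partial_iw=\partial_j(\varphi\,\partial_iw)-\partial_i(\varphi\,\partial_jw)$. Hence there are smooth matrix fields $\Psi_n$ such that
\begin{equation}\label{eq:stream}
(\sigma_n\cdot\nabla)w=\nabla\cdot(\Psi_n\nabla w),\qquad|\Psi_n|\leq\sqrt\mu/N.
\end{equation}

\subsection{Estimates uniform in the frequency}\label{ss:uniform}
Given $\mu\geq C_*^p$, let $\delta$ be as in Proposition \ref{p:local} with $\alpha=\frac12$, and put
\[
r_*=\frac{\delta}{4\pi N\sqrt{2\mu}}.
\]
Then $|\sigma(x)-\sigma(y)|\leq\delta/2$ for $|x-y|\leq r_*$, and $2\sqrt\mu\,r_*\leq1$. Throughout this subsection, $a$ is a progressive $\El$-valued field, and $w$ solves the homogeneous equation \eqref{eq:ito} on $\T^d$ with $w(0)=u_0$ as in Theorem \ref{t:quasi}.

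\begin{proposition}[Small oscillations at the scale of the noise]\label{p:uniform}
There exists $\mu_1=\mu_1(d,m,\Lambda,p)\geq C_*^p$ such that the following holds for $\mu\geq\mu_1$. Assume that for each $s\geq0$ there is an $\El$-valued field $A_s$, known at time $s$, with
\begin{equation}\label{eq:slow}
|a-A_s|\leq\delta/2\qquad\text{on }(s,s+r_*^2)\times\T^d.
\end{equation}
Then $\nabla w\in L^p(\Omega\times\R_+\times\T^d)$ and
\begin{equation}\label{eq:uniform}
\E\sup_{s,t\geq0,\ |t-s|\leq r_*^2}\|w(t)-w(s)\|_{L^\infty}^p\leq C(p,\mu)\,L^pN^{d+2-p/2}.
\end{equation}
\end{proposition}

We first treat the large scales, where \eqref{eq:slow} is not needed. Fix $t_0>0$ and $x_0$, and let $R_0=\min\{1,\sqrt{\mu t_0}\}$. For $0<R\leq R_0$ put
\[
\Cy_R=\Big(t_0-\frac{R^2}\mu,t_0\Big)\times B_R(x_0),\qquad\Ex(R)=\inf_c\Big\|\Big(\fint_{\Cy_R}|w-c|^2\Big)^{1/2}\Big\|_{L^{2p}(\Omega)}.
\]
The infimum is over $\F_{t_0-R^2/\mu}$-measurable $c\in L^{2p}(\Omega;\R^m)$. Since the admissible class grows as $R$ decreases,
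\begin{equation}\label{eq:monotone}
\Ex(R)\leq(R'/R)^{(d+2)/2}\,\Ex(R')\qquad\text{for }R\leq R'\leq R_0.
\end{equation}
For an admissible $c$, the function $\tilde w(t,x)=w(t_0+R^2(t-1)/\mu,\,x_0+Rx)-c$ is adapted to the rescaled filtration. On $[0,1]\times\R^d$ it solves
\begin{equation}\label{eq:eddy}
\dd\tilde w=\big[\mu^{-1}\nabla\cdot(\tilde a\nabla\tilde w)+\Delta\tilde w\big]\dd t+\sum_n(\tilde\sigma_n\cdot\nabla)\tilde w\,\dd\widetilde W^n.
\end{equation}
Here $\tilde a$ is $\El$-valued, $\tilde\sigma$ has intensity $1$, and \eqref{eq:stream} holds for $\tilde\sigma$ with $|\widetilde\Psi_n|\leq1/(NR)$. The cylinder $\Cy_{\theta R}$ becomes $\widetilde\Cy_\theta=(1-\theta^2,1)\times B_\theta$.

\begin{lemma}[Local energy estimates]\label{l:caccioppoli}
Let $\mu\geq1$. With $C=C(p)$ independent of $\mu$ and $N$,
\begin{equation}\label{eq:caccioppoli}
\Big\|\sup_{3/4<t<1}\|\tilde w(t)\|_{L^2(B_{1/2})}+\mu^{-1/2}\|\nabla\tilde w\|_{L^2(\widetilde\Cy_{1/2})}\Big\|_{L^{2p}(\Omega)}\leq C\|\tilde w\|_{L^{2p}(\Omega;L^2(\widetilde\Cy_1))}
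\end{equation}
and
\begin{equation}\label{eq:start}
\Ex(R_0)\leq CLR_0\,e^{-t_0}.
\end{equation}
\end{lemma}

\begin{proof}
For a smooth weight $\eta$ let $y(t)=\|\eta\tilde w(t)\|^2$. In It\^o's formula for $y$, the quadratic variation cancels the term $-2\|\eta\nabla\tilde w\|^2$ coming from the Laplacian. Since $\tilde\sigma_n$ is divergence-free, the martingale part is $\dd\mathcal M=-\sum_n(|\tilde w|^2,\tilde\sigma_n\cdot\nabla\eta^2)\,\dd\widetilde W^n$. By the inequalities of Young and Cauchy--Schwarz,
\begin{equation}\label{eq:local_energy}
\begin{aligned}
\dd y+\mu^{-1}\|\eta\nabla\tilde w\|^2\dd t&\leq C\big(|\tilde w|^2,\ |\nabla\eta|^2+|(\partial_t+\Delta)\eta^2|\big)\,\dd t+\dd\mathcal M,\\
\dd\langle\mathcal M\rangle&\leq Cy\,\big\||\nabla\eta|\,\tilde w\big\|^2\,\dd t.
\end{aligned}
\end{equation}
Take $\eta$ equal to $1$ on $\widetilde\Cy_{1/2}$ and vanishing at $t=0$ and outside $B_1$. Let $I=\|\tilde w\|^2_{L^2(\widetilde\Cy_1)}$. The Burkholder--Davis--Gundy inequality gives
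\[
\|\sup|\mathcal M|\|_{L^p(\Omega)}\leq\tfrac14\|\sup y\|_{L^p(\Omega)}+C\|I\|_{L^p(\Omega)}.
\]
The norm $\|\sup y\|_{L^p(\Omega)}$ is finite by \eqref{eq:energy_torus}, so it can be absorbed. This proves \eqref{eq:caccioppoli}.

If $\mu t_0\geq1$, then $R_0=1$. We take $c=\int_{\T^d}u_0$. By \eqref{eq:energy_torus} and the Poincar\'e inequality, $\|w(t)-c\|_{L^2(\T^d)}\leq Le^{-t}$, and \eqref{eq:start} follows.

If $\mu t_0<1$, then $\Cy_{R_0}$ starts at time $0$. We take $R=R_0$, $c=u_0(x_0)$ and $\eta=\rho$. Then $y(0)\leq CL^2R_0^2$, and \eqref{eq:local_energy} reads $\dd y\leq Cy\,\dd t+\dd\mathcal M$ with $\dd\langle\mathcal M\rangle\leq Cy^2\dd t$. It\^o's formula for $y^p$ and Gronwall's lemma give $\E\,y(t)^p\leq Cy(0)^p$ for $t\leq1$. This implies \eqref{eq:start}.
\end{proof}

\begin{lemma}[Local scaling limit]\label{l:decay}
There exist $\theta\in(0,\frac14)$ and $\mu_1\geq C_*^p$, depending only on $(d,m,\Lambda,p)$, such that
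\[
\Ex(\theta R)\leq\theta^{1/2}\Ex(R)\qquad\text{whenever }\mu\geq\mu_1\text{ and }\mu/N\leq R\leq R_0.
\]
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\mu$. Let $\No=\|\tilde w\|_{L^{2p}(\Omega;L^2(\widetilde\Cy_1))}$ and $G=\one_{\widetilde\Cy_{1/2}}\nabla\tilde w$. Let $Y$ solve, on $(0,1)\times\R^d$,
\[
\dd Y=(\Delta Y+\mu^{-1}\tilde aG)\,\dd t+\sum_n\widetilde\Psi_nG\,\dd\widetilde W^n,\qquad Y(0)=0.
\]
Since $NR\geq\mu$, we have $|\widetilde\Psi_n|\leq\mu^{-1}$. The energy estimate for the stochastic heat equation and \eqref{eq:caccioppoli} give
\[
\|\nabla Y\|_{L^{2p}(\Omega;L^2_{t,x})}\leq C\mu^{-1}\|G\|_{L^{2p}(\Omega;L^2_{t,x})}\leq C\mu^{-1/2}\No.
\]
By \eqref{eq:stream} and \eqref{eq:eddy}, almost every path of the adapted field $\bar w=\tilde w-\nabla\cdot Y$ solves the heat equation in $\widetilde\Cy_{1/2}$. Hence, for $\theta<\frac14$, the variable $c'=\bar w(1-\theta^2,0)$ is measurable at the rescaled time $1-\theta^2$, and
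\[
\sup_{\widetilde\Cy_\theta}|\bar w-c'|\leq C\theta\|\bar w\|_{L^2(\widetilde\Cy_{1/2})}.
\]
So $c+c'$ is admissible for $\Ex(\theta R)$. Taking the infimum over $c$, we get
\[
\Ex(\theta R)\leq C\big(\theta+\theta^{-(d+2)/2}\mu^{-1/2}\big)\Ex(R).
\]
It remains to choose first $\theta$ and then $\mu_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:uniform}]
Constants may now depend on $(p,\mu)$, but not on $N$.

\smallskip

\emph{Step 1: One cylinder.} Let $r=r(t_0)=\min\{r_*,\sqrt{t_0}/2\}$ and $R=2\sqrt\mu\,r$. Then $R\leq R_0$. We claim that
\begin{equation}\label{eq:excess}
\Ex(R)\leq CL\,\gamma(t_0),\qquad\text{where }\ \gamma(t_0)=\begin{cases}r&\text{if }t_0\leq4r_*^2,\\ e^{-t_0}r_*^{1/2}&\text{if }t_0>4r_*^2.\end{cases}
\end{equation}
In the first case $R=R_0$, and \eqref{eq:start} applies. In the second case $R$ is comparable to $1/N$ and $R\leq\mu/N$. Let $k$ be the largest integer with $\theta^kR_0\geq\mu/N$ if $R_0\geq\mu/N$, and let $k=0$ otherwise. Then $R\leq\theta^kR_0\leq CR$. By \eqref{eq:monotone}, Lemma \ref{l:decay} and \eqref{eq:start},
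\[
\Ex(R)\leq C\theta^{k/2}\Ex(R_0)\leq CLe^{-t_0}(RR_0)^{1/2}.
\]
This proves \eqref{eq:excess}.

The cylinder $(t_0-r^2,t_0)\times B_r(x_0)$ is contained in $\Cy_{R/2}$. After rescaling it to unit size, Proposition \ref{p:local} applies to $w-c$ with $\tau=1$, by \eqref{eq:slow} and the choice of $r_*$. We bound its right-hand side by \eqref{eq:caccioppoli} and \eqref{eq:excess}. With $\mathcal Q=[t_0-r^2/2,t_0]\times B_{r/2}(x_0)$, this gives
\begin{equation}\label{eq:one_cylinder}
\E\big(\operatorname{osc}_{\mathcal Q}w\big)^p+r^p\,\E\fint_{\mathcal Q}|\nabla w|^p\leq CL^p\gamma(t_0)^p.
\end{equation}

\smallskip

\emph{Step 2: Summation.} Let $T_j=4r_*^2(8/7)^j$ for integers $j\leq0$, and $T_j=4r_*^2+jr_*^2/2$ for $j\geq1$. With $r_j=r(T_j)$ we have $T_{j-1}=T_j-r_j^2/2$. Hence $[T_{j-1},T_j]\times\T^d$ is covered by $Cr_j^{-d}$ cylinders as in \eqref{eq:one_cylinder}. Summing the gradient bounds gives
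\[
\E\int_0^\infty\!\!\int_{\T^d}|\nabla w|^p\leq CL^p\big(r_*^2+r_*^{-p/2}\big)<\infty.
\]

Next, let $O_j=\sup_{s,t\in[T_{j-1},T_j]}\|w(t)-w(s)\|_{L^\infty}$. By \eqref{eq:one_cylinder}, $\E\,O_j^p\leq CL^pr_j^{-d}\gamma(T_j)^p$. Therefore
\[
\Big\|\sum_{j\leq0}O_j\Big\|_{L^p(\Omega)}^p\leq CL^pr_*^{p-d},\qquad\E\sup_{j\geq1}O_j^p\leq\sum_{j\geq1}\E\,O_j^p\leq CL^pr_*^{p/2-d-2}.
\]
Since $w$ is continuous in $L^2$ at time $0$, we have $\|w(t)-w(s)\|_{L^\infty}\leq\sum_{j\leq0}O_j+3\sup_{j\geq1}O_j$ whenever $|t-s|\leq r_*^2$. This proves \eqref{eq:uniform}.
\end{proof}

\subsection{Proof of Theorem \ref{t:quasi}}
The coefficient $A(t,x,u)$ is not known to satisfy \eqref{eq:slow}. We replace it by one that always does, and then show that the replacement has no effect with high probability. If $K=0$, then $a=A$ satisfies \eqref{eq:slow}, and the argument below applies with $w=u$ and an event $\Omega_0$ of full probability. So let $K>0$.

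\smallskip

\emph{Step 1: An auxiliary linear problem.} Let $\varepsilon=\delta/(4K)$, let $\Pi$ be the nearest-point projection of $\R^m$ onto $\{|y|\leq\varepsilon\}$, and let $s_k=kr_*^2$. Put $b_0=w(0)=u_0$. Suppose that $w$ is defined up to time $s_k$ and that $b_k$ is an $\F_{s_k}$-measurable field on $\T^d$. On $(s_k,s_{k+1}]$ set
\[
\hat u=b_k+\Pi(u-b_k),\qquad a(t,x)=A(t,x,\hat u(t,x)),
\]
and continue $w$ as the solution to the homogeneous linear equation \eqref{eq:ito} with this coefficient. Then define $b_{k+1}=b_k+\Pi(w(s_{k+1})-b_k)$.

If $s\in[s_k,s_{k+1})$, then $|\hat u-b_k|\leq2\varepsilon$ on $(s,s+r_*^2)\times\T^d$. Hence \eqref{eq:slow} holds with $A_s(t,x)=A(t,x,b_k(x))$. By Proposition \ref{p:uniform}, $\nabla w\in L^p(\Omega\times\R_+\times\T^d)$. Apply (F3) to $w-u_0$ multiplied by a spatial cutoff, using the Poincar\'e inequality to bound $w$ in $L^p$. It follows that $w$ almost surely has the regularity asserted in the theorem. By \eqref{eq:uniform} and Chebyshev's inequality, the event
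\[
\Omega_0=\Big\{\sup_{|t-s|\leq r_*^2}\|w(t)-w(s)\|_{L^\infty}\leq\varepsilon\Big\}
\]
has probability at least $1-C(KL)^pN^{d+2-p/2}$. We remove null sets from $\Omega_0$ as needed.

\smallskip

\emph{Step 2: $u=w$ on $\Omega_0$.} On $\Omega_0$, induction shows that $b_k=w(s_k)$ for all $k$. Hence, for $t\in(s_k,s_{k+1}]$, the point $w(t,x)$ lies in the closed ball with center $b_k(x)$ and radius $\varepsilon$. Since $\hat u(t,x)$ is the point of this ball nearest to $u(t,x)$,
\[
|u-\hat u|\leq|u-w|\qquad\text{on }\Omega_0.
\]
The difference $e=u-w$ has mean zero and $e(0)=0$. It satisfies \eqref{eq:energy_torus} with $F=A(\cdot,u)\nabla e+(A(\cdot,u)-A(\cdot,\hat u))\nabla w$. On $\Omega_0$, the inequalities of H\"older, Gagliardo--Nirenberg and Young give
\begin{align*}
\frac12\frac\dd{\dd t}\|e\|^2+\|\nabla e\|^2&\leq K\|\nabla w\|_{L^p}\|e\|_{L^{2p/(p-2)}}\|\nabla e\|\\
&\leq CK\|\nabla w\|_{L^p}\|e\|^{1-d/p}\|\nabla e\|^{1+d/p}\\
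&\leq\|\nabla e\|^2+C\big(K\|\nabla w\|_{L^p}\big)^{2p/(p-d)}\|e\|^2.
\end{align*}
Since $2p/(p-d)\leq p$, the factor in front of $\|e\|^2$ is locally integrable in time. Gronwall's lemma, applied path by path, gives $u=w$ on $\Omega_0$.

\smallskip

\emph{Step 3: Uniqueness.} Let $u'$ be another weak solution. The difference $e=u'-u$ satisfies \eqref{eq:energy_torus} with $F=A(\cdot,u')\nabla e+(A(\cdot,u')-A(\cdot,u))\nabla u$. Since $\nabla u\in L^p(\R_+\times\T^d)$ on $\Omega_0$, the computation of Step 2 gives $u'=u$ almost surely on $\Omega_0$.\qed

\begin{thebibliography}{99}

\bibitem{A24} A.~Agresti, \emph{On anomalous dissipation induced by transport noise}, arXiv:2405.03525.

\bibitem{A26} A.~Agresti, \emph{On the absence of blow-up in the 3D Navier--Stokes equations with transport noise}, arXiv:2607.15140.

\bibitem{AKT26} A.~Agresti, M.~Kniely and B.~Q.~Tang, \emph{Global classical solutions by transport noise for reaction--diffusion systems with entropy dissipation}, arXiv:2608.13332.

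\bibitem{ASV25} A.~Agresti, M.~Sauerbrey and M.~Veraar, \emph{A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth transport noise}, arXiv:2511.12692.

\bibitem{AL87} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{BMV24} S.~Bechtel, C.~Mooney and M.~Veraar, \emph{Counterexamples to maximal regularity for operators in divergence form}, Arch. Math. 123 (2024).

\bibitem{BV25} S.~Bechtel and M.~Veraar, \emph{An extrapolation result in the variational setting: improved regularity, compactness, and applications to quasilinear systems}, Stoch. Partial Differ. Equ. Anal. Comput. (2025).

\bibitem{BF13} L.~Beck and F.~Flandoli, \emph{A regularity theorem for quasilinear parabolic systems under random perturbations}, J. Evol. Equ. 13 (2013), 829--874. Preprint version: \emph{Random perturbations of nonlinear parabolic systems}, arXiv:1108.0026.

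\bibitem{B99} S.~G.~Bobkov, \emph{Isoperimetric and analytic inequalities for log-concave probability measures}, Ann. Probab. 27 (1999), 1903--1921.

\bibitem{CP98} L.~A.~Caffarelli and I.~Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998), 1--21.

\bibitem{CG16} R.~Catellier and M.~Gubinelli, \emph{Averaging along irregular curves and regularisation of ODEs}, Stochastic Process. Appl. 126 (2016), 2323--2366.

\bibitem{DG17} K.~Dareiotis and M.~Gerencs\'er, \emph{Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs}, J. Differential Equations 262 (2017), 615--632.

\bibitem{D07} A.~M.~Davie, \emph{Uniqueness of solutions of stochastic differential equations}, Int. Math. Res. Not. (2007), rnm124.

\bibitem{DG68} E.~De Giorgi, \emph{Un esempio di estremali discontinue per un problema variazionale di tipo ellittico}, Boll. Un. Mat. Ital. (4) 1 (1968), 135--137.

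\bibitem{FGL21} F.~Flandoli, L.~Galeati and D.~Luo, \emph{Delayed blow-up by transport noise}, Comm. Partial Differential Equations 46 (2021), 1757--1788.

\bibitem{FG95} F.~Flandoli and D.~Gatarek, \emph{Martingale and stationary solutions for stochastic Navier--Stokes equations}, Probab. Theory Related Fields 102 (1995), 367--391.

\bibitem{FGP10} F.~Flandoli, M.~Gubinelli and E.~Priola, \emph{Well-posedness of the transport equation by stochastic perturbation}, Invent. Math. 180 (2010), 1--53.

\bibitem{FL21} F.~Flandoli and D.~Luo, \emph{High mode transport noise improves vorticity blow-up control in 3D Navier--Stokes equations}, Probab. Theory Related Fields 180 (2021), 309--363.

\bibitem{G20} L.~Galeati, \emph{On the convergence of stochastic transport equations to a deterministic parabolic one}, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020), 833--868.

\bibitem{K94} E.~Kalita, \emph{On the H\"older continuity of solutions of nonlinear parabolic systems}, Comment. Math. Univ. Carolin. 35 (1994), 675--680.

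\bibitem{Kr99} N.~V.~Krylov, \emph{An analytic approach to SPDEs}, in: Stochastic Partial Differential Equations: Six Perspectives, Math. Surveys Monogr. 64, Amer. Math. Soc., 1999, 185--242.

\bibitem{LR15} W.~Liu and M.~R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.

\bibitem{Me63} N.~G.~Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa (3) 17 (1963), 189--206.

\bibitem{M17} C.~Mooney, \emph{Finite time blowup for parabolic systems in two dimensions}, Arch. Ration. Mech. Anal. 223 (2017), 1039--1055. Numbering refers to arXiv:1604.05616.

\bibitem{SJ95} J.~Star\'a and O.~John, \emph{Some (new) counterexamples of parabolic systems}, Comment. Math. Univ. Carolin. 36 (1995), 503--510.

\bibitem{SJM86} J.~Star\'a, O.~John and J.~Mal\'y, \emph{Counterexample to the regularity of weak solution of the quasilinear parabolic system}, Comment. Math. Univ. Carolin. 27 (1986), 123--136.

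\end{thebibliography}

\end{document}
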